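\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amscd}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}

\def\ZZ{{\mathbf Z}}
\def\RR{{\mathbf R}}
\def\CC{{\mathbf C}}
\def\PP{{\mathbf P}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cV{\mathcal{V}}
\def\fra{\mathfrak{a}}
\def\frm{\mathfrak{m}}

\DeclareMathOperator{\NS}{N}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\area}{area}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

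\title[Effectivity of pseudo-effective curve classes]{On the effectivity of pseudo-effective curve classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Nakayama, all pseudo-effective divisors on a smooth complex projective variety become effective after adding one fixed divisor. We show that the analogous statement for curves is false, and we find its sharp replacement. On a projective variety of dimension $n\geq 3$, in any characteristic, an integral pseudo-effective curve class of degree $m$ becomes effective after adding $O(m^{(n-2)/(n-1)})$ copies of a fixed curve. Over $\CC$ this exponent is optimal for every $n$. The upper bound comes from an effective form of Kleiman's criterion, whose exponent is optimal as well.
\end{abstract}

\maketitle

\section{Introduction}

Consider an $n$-dimensional projective variety $X$ over an algebraically closed field $k$, and an ample Cartier divisor $H$ on $X$. All our cycles have integer coefficients. A $1$-cycle $\alpha$ is \emph{pseudo-effective} if its class belongs to the closed cone of curves $\overline{\NE}(X)$, and its \emph{degree} is $(H\cdot\alpha)$. We say that $\alpha$ has \emph{effective class} if $\alpha$ itself, and not only a multiple, is numerically equivalent to an effective cycle. We are interested in how much has to be added to a pseudo-effective cycle in order to make its class effective. For $n\geq 2$ we put
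$$\theta=\theta(n):=\frac{n-2}{n-1}.$$
Our main theorem says that this exponent gives the answer.

\begin{theorem}\label{thm_main}
Let $n\geq 3$.
\begin{enumerate}
\item[i)] For every $X$ and $H$ as above, there is an effective $1$-cycle $\Gamma$ with the following property: if $m\geq 1$ and $\alpha$ is a pseudo-effective $1$-cycle of degree at most $m$, then $\alpha+\lceil m^{\theta}\rceil\Gamma$ has effective class.
\item[ii)] There is a smooth $n$-dimensional complex projective variety $X$ and a $1$-cycle $\alpha$ on $X$, which is a product of nef divisors, with the following property: for every $1$-cycle $\Gamma$ there is $c>0$ such that if $m\alpha+t\Gamma$ has effective class for integers $m\geq 1$ and $t\geq 0$, then $t\geq cm^{\theta}$.
\end{enumerate}
\end{theorem}

For divisors, a bounded correction is enough. Nakayama proved that on a smooth complex projective variety there is a divisor $A$ such that $|D+A|\neq\emptyset$ for every pseudo-effective divisor $D$, see \cite[Cor.~V.1.4]{Nakayama}. This is the starting point of his theory of numerical dimension, and it settles the case of smooth complex surfaces, where $\theta=0$. Other parts of that theory have been extended to cycles, for example in \cite{FL}, and one is led to ask whether a pseudo-effective cycle $\alpha$ always admits a cycle $\Gamma$ such that all $m\alpha+\Gamma$ have effective class. As far as we know, this was open in every codimension greater than one, for cycles of positive dimension. Convex geometry gives a positive answer when $\alpha$ lies in the interior of the cone, but on the boundary it only gives a correction of size $o(m)$. Theorem~\ref{thm_main} shows that the answer is negative for curves, and this implies a negative answer in the remaining cases as well, see Corollary~\ref{cor_cycles}.

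We deduce assertion i) from a quantitative form of Kleiman's duality between curves and nef divisors \cite{Kleiman}. It bounds the degree of a curve that detects the failure of nefness.

\begin{theorem}\label{thm_Kleiman}
Given $X$ and $H$ as above, there is $c>0$ with the following property. If $0<\epsilon\leq 1$ and $D$ is an $\RR$-Cartier $\RR$-divisor such that $H-D$ is nef and $D+\epsilon H$ is not nef, then there is an irreducible curve $C$ on $X$ with
$$(D\cdot C)<0\quad\text{and}\quad (H\cdot C)\leq \frac{c}{\epsilon^{n-1}}.$$
\end{theorem}

The condition on $H-D$ is only a normalization. We prove the theorem first in positive characteristic, and then pass to characteristic zero by reduction modulo primes. The argument cuts down a subvariety one step at a time, in the spirit of \cite{AS} and, in positive characteristic, of \cite{CTX}. At each step we lift sections by combining the trace of Frobenius with Serre vanishing, a technique that we take from \cite{Schwede} and \cite[\S 4]{CHMS}.

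The exponents in both theorems are optimal because of the following example.

\begin{theorem}\label{thm_example}
For every $n\geq 2$ there is a smooth $n$-dimensional complex projective variety $X$, with an ample divisor $H$, a nef divisor $L$ such that $(L^n)=0$, and $c>0$, such that
$$(L\cdot G)\geq c\,(H\cdot G)^{\theta}$$
for every nonzero effective $1$-cycle $G$ on $X$.
\end{theorem}

Here $X$ is the projectivization of a unitary flat bundle on a curve. Such varieties were used by Mumford for $n=2$ (see \cite[Ch.~I, \S 10]{Hartshorne}), and by Subramanian \cite{Subramanian} in general, to obtain non-ample divisors that are positive on all curves. What is new is the growth rate. We get it from the spectral gap theorem of Bourgain and Gamburd \cite{BG}. The idea of applying a spectral gap to orthogonal projections comes from the work of Lubotzky and Zelmanov \cite{LZ} on dimension expanders. This part of the argument is analytic, and we do not know whether the exponents are also optimal in positive characteristic.

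In \S 2 we recall what we need about curves, divisors, and the trace map. In \S 3 we prove a general statement that replaces a curve by one of controlled degree, and in \S 4 we bound the degrees of quotients of flat bundles. The three theorems are proved in \S 5, which ends with some consequences.

\section{Review of cones of curves and of the trace map}

Varieties, and in particular subvarieties, are integral. Let $X$ be a projective variety over $k$, with an ample Cartier divisor $H$. The group $\NS_1(X)$ of $1$-cycles modulo numerical equivalence is a lattice in a real vector space $\NS_1(X)_{\RR}$, whose dual is $\NS^1(X)_{\RR}$. We will use the following facts, all valid in arbitrary characteristic.

First, by \cite{Kleiman} (see also \cite[\S 1.4]{Lazarsfeld}), the classes in $\overline{\NE}(X)$ of degree at most a given number form a compact set, so only finitely many of them lie in $\NS_1(X)$. Moreover, the ample cone is the interior of the nef cone. Hence if $L$ is a nef, non-ample $\RR$-divisor, then the infimum of $(L\cdot C)/(H\cdot C)$ over the irreducible curves $C$ is zero.

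Second, if $P$ and $P'$ are nef Cartier divisors on a $d$-dimensional projective variety and $(P^d)>d\,(P^{d-1}\cdot P')$, then $P-P'$ is big. This is Siu's inequality, see \cite[Thm.~2.2.15]{Lazarsfeld}. All large multiples of a big Cartier divisor have nonzero sections, see \cite[Cor.~2.2.10]{Lazarsfeld}.

Third, if $T$ is a Cartier divisor and $A$ is a large enough multiple of $H$, then $T+A+P$ is globally generated for every nef Cartier divisor $P$. This follows from Fujita's vanishing theorem \cite{Fujita} and Castelnuovo-Mumford regularity.

We also need two elementary lemmas. The \emph{base locus} of a space $V$ of sections of a line bundle is the set of common zeros of its elements; it is equal to $X$ if $V=0$.

\begin{lemma}\label{lem_Bezout}
Let $M$ be a nef Cartier divisor on the $n$-dimensional projective variety $X$, let $j\geq 1$, and let $Z$ be an irreducible component of the base locus of some $V\subseteq H^0(X,\cO_X(jM))$. If $d=\dim(Z)\geq 1$, then
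$$(H\cdot M^{d-1}\cdot Z)\leq j^{n-d}(H\cdot M^{n-1}).$$
\end{lemma}

\begin{proof}
We construct subvarieties $X=Z_n\supset Z_{n-1}\supset\ldots\supset Z_d=Z$, with $\dim(Z_i)=i$. If $Z_i$ is given and $i>d$, then $Z_i$ strictly contains $Z$, so it does not lie in the base locus. Choose $s\in V$ with $s\vert_{Z_i}\neq 0$, and let $Z_{i-1}$ be a component of the zero set of $s\vert_{Z_i}$ that contains $Z$. Since $H$ and $M$ are nef, we have $(H\cdot M^{i-2}\cdot Z_{i-1})\leq j(H\cdot M^{i-1}\cdot Z_i)$. The lemma follows by combining these inequalities.
\end{proof}

\begin{lemma}\label{lem_lift_curves}
Let $f\colon Y\to X$ be a surjective morphism of projective varieties, and let $H_Y$ be an ample Cartier divisor on $Y$. There is $\lambda\geq 1$ such that every irreducible curve on $X$ is the image of an irreducible curve $C'$ on $Y$ with $(H_Y\cdot C')\leq\lambda (f^*H\cdot C')$.
\end{lemma}

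\begin{proof}
We show by induction on $\dim(W)$ that such a $\lambda$ exists for the curves contained in a given subvariety $W$ of $X$. We may assume that $\dim(W)\geq 1$. Choose a subvariety $W'$ of $Y$ that maps onto $W$ and has the same dimension. Since $f^*H$ is big on $W'$, for some integer $\lambda\geq 1$ the restriction of $\lambda f^*H-H_Y$ to $W'$ has a nonzero section. Let $T$ be its zero set. A curve in $W$ that is not contained in $f(T)$ is the image of a curve $C'\subseteq W'$ that is not contained in $T$, and $C'$ satisfies the required inequality. The other curves lie in the components of $f(T)$, to which the induction hypothesis applies.
\end{proof}

Suppose now that $X$ is smooth and that ${\rm char}(k)=p>0$. Let $F$ be the absolute Frobenius morphism. For $q=p^e$, duality for $F^e$ gives the trace map $t^e\colon F^e_*\omega_X\to\omega_X$, and the induced pairing of locally free sheaves $F^e_*\cO_X\otimes F^e_*\omega_X\to\omega_X$ is perfect. Let $Z$ be a subvariety with generic point $\eta$, let $\frm$ be the maximal ideal of $\cO_{X,\eta}$, and let $\frm^{[q]}$ be the ideal generated by the $q$-th powers of the elements of $\frm$. The perfectness of the pairing implies that for $f\in\cO_{X,\eta}$ we have
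\begin{equation}\label{eq_Fedder}
t^e\big(F^e_*(f\omega_{X,\eta})\big)\subseteq\frm\,\omega_{X,\eta}\quad\text{if and only if}\quad f\in\frm^{[q]}
\end{equation}
(cf. \cite{Fedder}).

Let $N$ be a divisor on $X$, and put $\cA=\omega_X(N)$. Given $e\geq 1$ and a section $\sigma$ of $\cO_X((q-1)N)$, multiplication by $\sigma$ followed by the trace gives
$$\Phi\colon F^e_*\cA\longrightarrow F^e_*(\omega_X(qN))\simeq (F^e_*\omega_X)\otimes\cO_X(N)\longrightarrow\cA.$$
We say that $Z$ is a \emph{center} of $\sigma$ if, in a trivialization at $\eta$, we have
$$\sigma\frm\subseteq\frm^{[q]}\quad\text{and}\quad\sigma\notin\frm^{[q]}.$$
This is a special case of the notion of $F$-pure center, see \cite{Schwede}. We allow $Z=X$, when the condition just says that $\sigma\neq 0$. By (\ref{eq_Fedder}), the first condition gives $\Phi(F^e_*(\cI_Z\cA))\subseteq\cI_Z\cA$; indeed, since $Z$ is integral, this inclusion can be checked at $\eta$. Hence $\Phi$ induces a map $\Phi_Z\colon F^e_*(\cA\vert_Z)\to\cA\vert_Z$, and the second condition says that $\Phi_Z$ is surjective at $\eta$. The iterates
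$$\Phi^i\colon F^{ie}_*\cA\to\cA\quad\text{and}\quad\Phi_Z^i\colon F^{ie}_*(\cA\vert_Z)\to\cA\vert_Z$$
are compatible with restriction to $Z$, and $\Phi^i_Z$ is again surjective at $\eta$. We use the same symbols for the twists of these maps by line bundles.

\section{A general statement about curves of small degree}

The goal of this section is Proposition~\ref{prop_small_curve}. In the two lemmas that precede it, $X$ is a smooth $n$-dimensional projective variety over an algebraically closed field of characteristic $p>0$, the divisor $H$ is very ample, and $M$ is an ample, globally generated divisor.

The first lemma turns a component of a base locus into a center, at a cost that does not depend on the scheme structure of the base locus. The number $\nu$ in its proof is the one used in \cite{MTW} to define $F$-thresholds.

\begin{lemma}\label{lem_center}
Let $j\geq 1$, let $Z$ be an irreducible component of the base locus of $V\subseteq H^0(X,\cO_X(jM))$, and put $N=(nj+1)M$. For all large $q=p^e$ there is a section $\sigma$ of $\cO_X((q-1)N)$ having $Z$ as a center.
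\end{lemma}

\begin{proof}
We trivialize $\cO_X(M)$ at the generic point $\eta$ of $Z$. Let $\fra\subseteq\cO_{X,\eta}$ be the ideal generated by $V$. By assumption, $\frm^{\ell}\subseteq\fra\subseteq\frm$ for some $\ell\geq 1$. Choose $r\geq 1$ such that $\cI_Z\otimes\cO_X(rM)$ is globally generated, and suppose that $q-1\geq r\ell$.

Let $\nu\geq 0$ be the largest integer such that $\fra^{\nu}\not\subseteq\frm^{[q]}$, where the zeroth power of any ideal is the unit ideal. Since $\frm$ is generated by at most $n$ elements, we have $\nu\leq n(q-1)$. There is a product $f$ of $\nu$ elements of $V$ such that $f\notin\frm^{[q]}$, and the maximality of $\nu$ gives $f\frm^{\ell}\subseteq f\fra\subseteq\frm^{[q]}$.

Now let $\mu\geq 0$ be the largest integer such that $f\frm^{\mu}\not\subseteq\frm^{[q]}$, so that $\mu<\ell$. There is a product $g$ of $\mu$ global sections of $\cI_Z\otimes\cO_X(rM)$ such that $fg\notin\frm^{[q]}$, and the maximality of $\mu$ gives $fg\frm\subseteq\frm^{[q]}$. Note that $fg$ is a global section of $\cO_X((j\nu+r\mu)M)$, and
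$$j\nu+r\mu\leq (q-1)(nj+1).$$
We obtain $\sigma$ by multiplying $fg$ by a suitable power of a section of $\cO_X(M)$ that does not vanish at $\eta$.
\end{proof}

In the next lemma, the use of Castelnuovo-Mumford regularity for Frobenius push-forwards follows \cite{Keeler}.

\begin{lemma}\label{lem_lifting}
Let $N$ be a divisor on $X$, and let $Z$ be a center of a section of $\cO_X((q-1)N)$, where $q=p^e$. Suppose that $(M-bH)\vert_Z$ is big for an integer $b\geq n+1$, and that $C_0\subseteq Z$ is an irreducible curve with
$$\big((K_X+N+M+(n+1-b)H)\cdot C_0\big)<0.$$
Then some global section of $\cO_X(K_X+N+M)$ vanishes on $C_0$, but not on $Z$.
\end{lemma}

\begin{proof}
Let $\cA$, $\Phi$, and $\Phi_Z$ be as in \S 2. If $i$ is large enough and $Q=q^i$, then the following hold:
\begin{enumerate}
\item[a)] The restriction map $H^0(X,\cA(QM))\to H^0(Z,\cA(QM)\vert_Z)$ is surjective.
\item[b)] The sheaf $\cG=F^{ie}_*(\cA\vert_Z)\otimes\cO_Z((n+1)H)$ is globally generated.
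\item[c)] There is a nonzero section $u$ of $\cO_Z(Q(M-bH))$.
\end{enumerate}
Indeed, a) follows from Serre vanishing and c) from bigness. For b), Serre vanishing gives
$$H^l(Z,\cG(-lH))\simeq H^l\big(Z,\cA(Q(n+1-l)H)\vert_Z\big)=0\quad\text{for}\ 1\leq l\leq n,$$
so that $\cG$ is $0$-regular with respect to $H$.

Multiplication by $u$ followed by $\Phi_Z^i$ defines a map
$$\cG\longrightarrow\cA(M+(n+1-b)H)\vert_Z.$$
It is nonzero, since at the generic point of $Z$ the section $u$ is invertible and $\Phi^i_Z$ is surjective. By b), there is a section $w$ of $\cA(Q(n+1)H)\vert_Z$ such that $s=\Phi^i_Z(uw)$ is nonzero. As $s$ is a section of a line bundle of negative degree on $C_0$, it vanishes on $C_0$.

Choose a nonzero section $h$ of $\cO_Z((b-n-1)H)$. Then $hs=\Phi_Z^i(h^Quw)$ is in the image of the right vertical map in the commutative diagram
$$
\begin{CD}
H^0(X,\cA(QM))@>>>H^0(Z,\cA(QM)\vert_Z)\\
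@V{\Phi^i}VV @VV{\Phi^i_Z}V\\
H^0(X,\cA(M))@>>>H^0(Z,\cA(M)\vert_Z).
\end{CD}
$$
By a), the section $hs$ lifts to $X$. It is nonzero and it vanishes on $C_0$, so any lift has the required properties.
\end{proof}

\begin{proposition}\label{prop_small_curve}
For every $n\geq 1$ there is a constant $c_n$ with the following property. Let $X$ be a smooth $n$-dimensional projective variety over an algebraically closed field of any characteristic, let $H$ be a very ample divisor, and let $M$ be an ample divisor such that $M$ and $M-K_X$ are globally generated. Suppose that $(M\cdot C_0)\leq a(H\cdot C_0)$ for some irreducible curve $C_0$ and some integer $a\geq 1$. Then there is an irreducible curve $C$ such that
\begin{equation}\label{eq_small_curve}
(M\cdot C)\leq c_na\,(H\cdot C)\quad\text{and}\quad (H\cdot C)\leq c_n\,(H\cdot M^{n-1}).
\end{equation}
\end{proposition}

\begin{proof}
We define $j_0=1$ and $j_{i+1}=nj_i+3$, and we put
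$$b=j_na+n+2\quad\text{and}\quad c_n=\max\{j_n^n,\ n(j_n+n+2)\}.$$

Suppose first that the characteristic is positive. Let $B_i$ be the base locus of $V_i=H^0(X,\cI_{C_0}\otimes\cO_X(j_iM))$. Since $M$ is globally generated, we have
$$B_0\supseteq B_1\supseteq\ldots\supseteq B_n\supseteq C_0.$$
We claim that for some $i\leq n-1$ there is an irreducible component $Z$ of $B_i$ that contains $C_0$ and such that $(M-bH)\vert_Z$ is not big.

Assume that this is not the case, and let $Z$ be a component of $B_i$ containing $C_0$, where $i\leq n-1$. By Lemma~\ref{lem_center}, $Z$ is a center for $N=(nj_i+1)M$. Since $M-K_X$ is nef, we have
$$\big((K_X+N+M+(n+1-b)H)\cdot C_0\big)\leq (j_{i+1}a+n+1-b)(H\cdot C_0)<0.$$
Lemma~\ref{lem_lifting} thus gives a section of $\cO_X(K_X+N+M)$ that vanishes on $C_0$, but not on $Z$. Multiplying it by a section of $\cO_X(M-K_X)$ that does not vanish on $Z$, we get an element of $V_{i+1}$ that does not vanish on $Z$. Therefore every component of $B_{i+1}$ containing $C_0$ is strictly contained in a component of $B_i$. It follows that the components of $B_n$ containing $C_0$ have dimension at most $0$. This contradiction proves the claim.

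Let $Z$ be as in the claim, and let $d=\dim(Z)\geq 1$. Since $M$ is ample and globally generated, $M^{d-1}\cdot Z$ is represented by a nonzero effective $1$-cycle $G$. Siu's inequality and Lemma~\ref{lem_Bezout} give
$$(M\cdot G)\leq db\,(H\cdot G)\quad\text{and}\quad (H\cdot G)\leq j_i^{n-d}(H\cdot M^{n-1}).$$
As $db\leq c_na$, some component $C$ of $G$ satisfies (\ref{eq_small_curve}).

Suppose now that ${\rm char}(k)=0$. We spread out $X$, $H$, $M$, and $C_0$ over $S={\rm Spec}(R)$, for a finitely generated subring $R$ of $k$. After shrinking $S$, we may assume that the hypotheses hold on every geometric fiber, with the same intersection numbers. An integral curve of degree $\delta$ in projective space has arithmetic genus between $0$ and $(\delta-1)(\delta-2)/2$. Hence the integral curves of degree at most $c_n(H\cdot M^{n-1})$ in the geometric fibers have finitely many Hilbert polynomials. The relative Hilbert scheme for these polynomials is projective over $S$, and the degrees of $H$ and $M$ on the subschemes that it parametrizes are locally constant. Let $\cH$ be the union of the connected components on which these degrees satisfy (\ref{eq_small_curve}).

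By the first part of the proof, the image of $\cH\to S$ contains all closed points. This image is closed, so it is equal to $S$. Therefore $X$ contains a one-dimensional subscheme whose cycle satisfies (\ref{eq_small_curve}), and then so does one of its irreducible components.
\end{proof}

\section{A lower bound for quotients of flat bundles}

In this section we work over $\CC$, and we fix $n\geq 2$. Suppose that $g_1,\ldots,g_s\in\SU(n)$ have algebraic entries and generate a dense subgroup. The main theorem of \cite{BG} says that the averaging operator $T=\frac{1}{2s}\sum_i(g_i+g_i^{-1})$ on $L^2(\SU(n))$ has a spectral gap, that is, its spectrum on the functions of mean zero is bounded away from $1$. Note that
$$\sum_{i=1}^s|g_iv-v|^2=2s\,\langle v-Tv,v\rangle,$$
and that every nontrivial irreducible representation of $\SU(n)$ occurs among the functions of mean zero. It follows that there is $\kappa>0$ such that
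\begin{equation}\label{eq_gap}
\sum_{i=1}^s|g_iv-v|^2\geq\kappa|v|^2\quad\text{for all}\ v\in W,
\end{equation}
whenever $W$ is a finite-dimensional unitary representation of $\SU(n)$ with no nonzero invariant vectors.

For instance, we may take $s=2n-2$, and let the $g_i$ be the matrices
$$\frac15\begin{pmatrix}3+4\sqrt{-1}&0\\0&3-4\sqrt{-1}\end{pmatrix}\quad\text{and}\quad\frac15\begin{pmatrix}3&4\\-4&3\end{pmatrix}$$
acting on each pair of consecutive coordinates. Both have infinite order, since their eigenvalues are not algebraic integers. The Lie algebras of the two circles that they generate topologically generate $\mathfrak{su}(2)$, and these $n-1$ copies of $\mathfrak{su}(2)$ generate $\mathfrak{su}(n)$.

Let $B$ be a smooth projective curve of genus at least $s$. Since $\pi_1(B)$ surjects onto a free group of rank $s$, there is a homomorphism $\pi_1(B)\to\SU(n)$ taking suitable elements $\gamma_1,\ldots,\gamma_s$ to $g_1,\ldots,g_s$. We fix this homomorphism, and also a Hermitian metric on $B$. Every finite-dimensional unitary representation of $\SU(n)$ now defines a holomorphic Hermitian vector bundle on $B$, with a flat unitary connection $\nabla$.

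\begin{lemma}\label{lem_Poincare}
There is $c>0$ such that if $W$ is a finite-dimensional unitary representation of $\SU(n)$ with no nonzero invariant vectors, and $u$ is a smooth section of the associated bundle, then
$$\int_B|\nabla u|^2\geq c\int_B|u|^2.$$
\end{lemma}

\begin{proof}
We view $u$ as an equivariant map from the universal cover $\widetilde{B}$ to $W$, and we put $I=\int_B|\nabla u|^2$. Let $\Delta\subset\widetilde{B}$ be a relatively compact fundamental domain, and let $\Omega$ be a relatively compact disc containing $\Delta$ and all $\gamma_i\Delta$. Let $v\in W$ be the mean value of $u$ on $\Omega$. We apply the Poincar\'{e} inequality on $\Omega$ to the coordinates of $u$ in an orthonormal basis. Since $\Omega$ is covered by finitely many translates of $\Delta$, we obtain
$$\int_{\Omega}|u-v|^2\leq c_1I,$$
with $c_1$ independent of $W$ and $u$. For $x\in\Delta$, equivariance gives
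$$g_iv-v=g_i(v-u(x))+(u(\gamma_ix)-v).$$
By integrating over $\Delta$, we get $\area(B)\,|g_iv-v|^2\leq 4c_1I$. It follows from (\ref{eq_gap}) that $\area(B)\,|v|^2\leq 4sc_1I/\kappa$, and therefore
$$\int_B|u|^2\leq 2\int_{\Delta}|u-v|^2+2\area(B)\,|v|^2\leq\left(2c_1+\frac{8sc_1}{\kappa}\right)I.$$
\end{proof}

Let $\cE$ be the bundle on $B$ associated to the standard representation $\CC^n$. It has rank $n$ and degree $0$. The next result says that its symmetric powers are stable by a margin that does not depend on the power.

\begin{proposition}\label{prop_quotients}
There is $c>0$ such that for every $j\geq 1$ and every quotient bundle $\cQ$ of $\Sym^j(\cE)$ of rank $r\leq\frac12{\rm rank}(\Sym^j(\cE))$, we have $\deg(\cQ)\geq cr$.
\end{proposition}

\begin{proof}
Let $\cV=\Sym^j(\cE)$, let $R$ be its rank, and let $\Pi$ be the orthogonal projection onto the orthogonal complement of the kernel of $\cV\to\cQ$. Since $\cV$ is flat, the Chern-Weil formula for subbundles (see \cite[Lem.~3.2]{Simpson}) says that $\deg(\cQ)$ is equal to $\int_B|\overline{\partial}\Pi|^2$, up to a universal positive factor. Here we use the Hilbert-Schmidt norm. As $\Pi$ is self-adjoint, the $(1,0)$ and $(0,1)$ parts of $\nabla\Pi$ have the same norm, hence
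$$\deg(\cQ)=c_0\int_B|\nabla\Pi|^2$$
for a universal constant $c_0>0$.

The endomorphism $u=\Pi-\frac{r}{R}{\rm Id}$ has trace zero, and it satisfies
$$\nabla u=\nabla\Pi\quad\text{and}\quad |u|^2=r\left(1-\frac rR\right)\geq \frac r2.$$
The representation $\Sym^j(\CC^n)$ is irreducible, so by Schur's lemma the space of its endomorphisms of trace zero has no nonzero invariant vectors. We conclude by applying Lemma~\ref{lem_Poincare} to $u$.
\end{proof}

\section{Proofs of the main results}

We begin with the effective form of Kleiman's criterion.

\medskip
\noindent{\bf Theorem \ref{thm_Kleiman}.} {\it Let $X$ be an $n$-dimensional projective variety and $H$ an ample Cartier divisor on $X$. There is $c>0$ such that whenever $0<\epsilon\leq 1$ and $D$ is an $\RR$-Cartier $\RR$-divisor with $H-D$ nef and $D+\epsilon H$ not nef, there is an irreducible curve $C$ with $(D\cdot C)<0$ and $(H\cdot C)\leq c/\epsilon^{n-1}$.}

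\begin{proof}
Suppose first that $X$ is smooth and $H$ is very ample. We fix ample divisors $A_1,\ldots,A_{\rho}$ whose classes form a basis of $\NS^1(X)_{\RR}$, and an ample divisor $A$ such that $A+P$ and $A-K_X+P$ are globally generated for every nef divisor $P$. We also fix an integer $a\geq 1$ such that $aH-A-\sum_iA_i$ is nef.

Given $D$ and $\epsilon$, let $\tau$ be the smallest real number such that $D+\tau H$ is nef, so that $\tau>\epsilon$. Put
$$L=\frac{1}{1+\tau}(D+\tau H)\quad\text{and}\quad y=\frac{2c_n(a+1)}{\epsilon}.$$
Then $L$ is nef and not ample, and $H-L=\frac{1}{1+\tau}(H-D)$ is nef. We write $yL\equiv\sum_ix_iA_i$, and consider
$$M=A+\sum_{i=1}^{\rho}\lceil x_i\rceil A_i.$$
The divisor $\sum_i\lceil x_i\rceil A_i$ is nef. Hence $M$ is ample, and $M$ and $M-K_X$ are globally generated. Furthermore, both $M-yL$ and $yL+aH-M$ are nef.

Since $L$ is not ample, there is an irreducible curve $C_0$ with $y(L\cdot C_0)\leq (H\cdot C_0)$, and thus $(M\cdot C_0)\leq (a+1)(H\cdot C_0)$. Proposition~\ref{prop_small_curve} gives an irreducible curve $C$ such that
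$$y(L\cdot C)\leq (M\cdot C)\leq c_n(a+1)(H\cdot C)$$
and
$$(H\cdot C)\leq c_n(H\cdot M^{n-1})\leq c_n(y+a)^{n-1}(H^n).$$
The last quantity is at most $c/\epsilon^{n-1}$, with $c$ independent of $D$ and $\epsilon$. Moreover,
$$(L\cdot C)\leq\frac{\epsilon}{2}(H\cdot C)<\frac{\tau}{1+\tau}(H\cdot C),$$
which says that $(D\cdot C)<0$.

In general, by \cite{deJong} there is a surjective morphism $f\colon Y\to X$, with $Y$ smooth and projective of dimension $n$. Choose a very ample divisor $H_Y$ such that $H_Y-f^*H$ is nef, and let $\lambda$ be as in Lemma~\ref{lem_lift_curves}. Then $H_Y-f^*D$ is nef. By applying that lemma to a curve on which $D+\epsilon H$ is negative, we see that $f^*D+\frac{\epsilon}{\lambda}H_Y$ is not nef. The first case gives an irreducible curve $C'$ on $Y$ with $(f^*D\cdot C')<0$ and $(H_Y\cdot C')\leq c\lambda^{n-1}/\epsilon^{n-1}$. Its image $C$ is a curve with $(D\cdot C)<0$ and $(H\cdot C)\leq(H_Y\cdot C')$.
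\end{proof}

We turn to the example. With $B$ and $\cE$ as in \S 4, let $\pi\colon X=\PP(\cE)\to B$ be the bundle of one-dimensional quotients of $\cE$. Let $L$ be a divisor such that $\cO_X(L)\simeq\cO_{\PP(\cE)}(1)$, let $S$ be a fiber of $\pi$, and put $H=L+S$. We have
\begin{equation}\label{eq_numbers}
(L^n)=\deg(\cE)=0\quad\text{and}\quad (H\cdot L^{n-1})=1.
\end{equation}

\medskip
\noindent{\bf Theorem \ref{thm_example}.} {\it With this notation, $L$ is nef, $H$ is ample, and there is $c>0$ such that $(L\cdot G)\geq c(H\cdot G)^{\theta}$ for every nonzero effective $1$-cycle $G$ on $X$.}

\begin{proof}
Let $C$ be an irreducible curve that dominates $B$. We denote by $f\colon\widetilde{C}\to B$ the induced morphism from its normalization, and by $m=(S\cdot C)$ the degree of $f$. Put
$$j=\big\lceil (2m\,(n-1)!)^{1/(n-1)}\big\rceil.$$
Then $j\leq 4n\,m^{1/(n-1)}$, and the rank of $\Sym^j(\cE)$ is at least $j^{n-1}/(n-1)!\geq 2m$.

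Let $\cG$ be the pull-back of $\cO_X(jL)$ to $\widetilde{C}$. The surjection $f^*\Sym^j(\cE)\to\cG$ corresponds to a nonzero map $\Sym^j(\cE)\to f_*\cG$. Its image $\cQ$ is a vector bundle of rank $r$, with $1\leq r\leq m$. If $c_1$ is the constant in Proposition~\ref{prop_quotients}, then
\begin{equation}\label{eq_lower}
\deg(\cQ)\geq c_1r.
\end{equation}

In order to bound $\deg(\cQ)$ from above, consider a Galois closure $g\colon B'\to B$ of $f$, and the $m$ morphisms $\tau_1,\ldots,\tau_m\colon B'\to\widetilde{C}$ over $B$. Each of them has degree $\deg(g)/m$. The natural map $g^*f_*\cG\to\bigoplus_i\tau_i^*\cG$ is generically an isomorphism. Hence the projection of $g^*\cQ$ to the sum of $r$ suitable summands is generically an isomorphism. By taking determinants and dividing by $\deg(g)$, we obtain
\begin{equation}\label{eq_upper}
\deg(\cQ)\leq\frac{r\deg(\cG)}{m}=\frac{rj(L\cdot C)}{m}.
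\end{equation}
It follows from (\ref{eq_lower}) and (\ref{eq_upper}) that
\begin{equation}\label{eq_horizontal}
(L\cdot C)\geq c_2(S\cdot C)^{\theta},\quad\text{where}\ c_2=\frac{c_1}{4n}.
\end{equation}

Since $L$ is $\pi$-ample, it is also positive on the curves contained in fibers. Thus $(L\cdot C)\geq 1$ for every irreducible curve $C$, and in particular $L$ is nef. As $L+tS$ is ample for $t\gg 0$, it follows that $H$ is ample. If $C$ dominates $B$, then (\ref{eq_horizontal}) and $0\leq\theta<1$ give
$$(H\cdot C)^{\theta}\leq (L\cdot C)^{\theta}+(S\cdot C)^{\theta}\leq(1+c_2^{-1})(L\cdot C).$$
The inequality between the outer terms also holds if $C$ lies in a fiber, since in that case $(H\cdot C)=(L\cdot C)$. Finally, if $G=\sum_iC_i$, with the $C_i$ irreducible and not necessarily distinct, then
$$(H\cdot G)^{\theta}\leq\sum_i(H\cdot C_i)^{\theta}\leq (1+c_2^{-1})(L\cdot G).$$
\end{proof}

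\begin{remark}\label{rem_optimal}
The exponent $n-1$ in Theorem~\ref{thm_Kleiman} cannot be lowered. Indeed, on the above variety take $D=L-2\epsilon H$. Then $H-D$ is nef, while $D+\epsilon H$ is not nef by (\ref{eq_numbers}). If $(D\cdot C)<0$, then $c(H\cdot C)^{\theta}<2\epsilon(H\cdot C)$, hence $(H\cdot C)>(c/2\epsilon)^{n-1}$.
\end{remark}

The main theorem follows from the two results that we have just proved.

\medskip
\noindent{\bf Theorem \ref{thm_main}.} {\it Let $n\geq 3$.
\begin{enumerate}
\item[i)] If $H$ is an ample Cartier divisor on an $n$-dimensional projective variety $X$, then there is an effective $1$-cycle $\Gamma$ such that $\alpha+\lceil m^{\theta}\rceil\Gamma$ has effective class for every $m\geq 1$ and every pseudo-effective $1$-cycle $\alpha$ of degree at most $m$.
\item[ii)] Let $X$ and $L$ be as in Theorem~\ref{thm_example}, and let $\alpha$ be a cycle representing $L^{n-1}$. For every $1$-cycle $\Gamma$ there is $c>0$ such that if $m\alpha+t\Gamma$ has effective class for integers $m\geq 1$ and $t\geq 0$, then $t\geq cm^{\theta}$.
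\end{enumerate}}

\begin{proof}
We first prove i). Let $\rho$ be the rank of $\NS_1(X)$, and choose irreducible curves $C_1,\ldots,C_s$ whose classes generate this group. Then $\|D\|=\sum_i|(D\cdot C_i)|$ is a norm on $\NS^1(X)_{\RR}$. Since $H$ is ample, there is an integer $\lambda\geq 1$ such that $\lambda\|D\|H-D$ is nef for all $D$. We put $\Gamma_0=\lambda\sum_iC_i$. Let $c\geq 1$ be a constant as in Theorem~\ref{thm_Kleiman}, taken so large that every $C_i$ has degree at most $c$.

For $0<\epsilon\leq 1$, let $\Sigma_{\epsilon}$ be the convex cone generated by the classes of the irreducible curves of degree at most $c/\epsilon^{n-1}$. There are finitely many such classes, so $\Sigma_{\epsilon}$ is closed. It contains the classes of the $C_i$. We claim that if $\alpha$ is pseudo-effective of degree at most $m$, then
\begin{equation}\label{eq_cone}
\alpha+\epsilon m\,\Gamma_0\in\Sigma_{\epsilon}.
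\end{equation}
By duality, it is enough to test this against a nonzero class $D\in\NS^1(X)_{\RR}$ that is non-negative on $\Sigma_{\epsilon}$. Such a class satisfies $(D\cdot\Gamma_0)=\lambda\|D\|$, and after rescaling we may assume that this number is $1$. Then $H-D$ is nef, so Theorem~\ref{thm_Kleiman} implies that $D+\epsilon H$ is nef. Hence $(D\cdot\alpha)\geq-\epsilon m$, which proves (\ref{eq_cone}).

Let $m_0=2\rho c$. Suppose that $m\geq m_0$ is a real number and that $\alpha$ is a pseudo-effective $1$-cycle of degree at most $m$. We take $\epsilon=(m_0/m)^{1/(n-1)}$ and $t=\lceil\epsilon m\rceil$. Note that $t\leq c_1m^{\theta}$, where $c_1=m_0^{1/(n-1)}+1$. By (\ref{eq_cone}) and Carath\'{e}odory's theorem, we can write
$$\alpha+t\Gamma_0\equiv\sum_{i=1}^{\rho}a_iG_i,$$
where the $a_i$ are non-negative real numbers and the $G_i$ are irreducible curves of degree at most $c/\epsilon^{n-1}=m/2\rho$. The cycle
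$$\alpha'=\alpha+t\Gamma_0-\sum_{i=1}^{\rho}\lfloor a_i\rfloor G_i$$
is numerically equivalent to $\sum_i(a_i-\lfloor a_i\rfloor)G_i$. It is therefore pseudo-effective, of degree at most $m/2$. We have thus written $\alpha+t\Gamma_0$ as the sum of an effective cycle and a pseudo-effective cycle for which the degree bound is halved.

We repeat this step until the degree bound is less than $m_0$; if $m<m_0$, no step is needed. Since $n\geq 3$, we have $\theta>0$, so the total number of copies of $\Gamma_0$ that we add is at most
$$\sum_{i\geq 0}c_1\left(\frac{m}{2^i}\right)^{\theta}=\frac{c_1}{1-2^{-\theta}}\,m^{\theta}.$$
Only finitely many pseudo-effective classes in $\NS_1(X)$ have degree less than $m_0$. Each of them is an integer linear combination of the $C_i$, so there is an integer $t_0\geq 0$ such that all of them become effective after adding $t_0\Gamma_0$. We may therefore take $\Gamma=\ell\,\Gamma_0$, for any integer $\ell\geq t_0+c_1/(1-2^{-\theta})$.

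We now prove ii). Let $\mu=\max\{1,|(H\cdot\Gamma)|,|(L\cdot\Gamma)|\}$, and suppose that $m\alpha+t\Gamma\equiv G$, with $G$ effective. If $t\mu\geq m/2$, then $t\geq m^{\theta}/2\mu$. Otherwise, (\ref{eq_numbers}) gives
$$(H\cdot G)=m+t(H\cdot\Gamma)>\frac m2\quad\text{and}\quad (L\cdot G)=t(L\cdot\Gamma)\leq t\mu.$$
In this case $G\neq 0$, and Theorem~\ref{thm_example} gives $t\mu\geq c(m/2)^{\theta}$.
\end{proof}

We end with two consequences. The first one shows that, among cycles of positive dimension and codimension, Nakayama's theorem holds only for divisors.

\begin{corollary}\label{cor_cycles}
If $1\leq d\leq N-2$, then there is a smooth $N$-dimensional complex projective variety $Y$ and a $d$-cycle $\beta$ on $Y$, which is a product of nef divisors, such that for every $d$-cycle $\Gamma$, the cycle $m\beta+\Gamma$ is numerically equivalent to an effective cycle for only finitely many $m\geq 1$.
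\end{corollary}

\begin{proof}
Let $X$ and $\alpha$ be as in Theorem~\ref{thm_main}~ii), with $n=N-d+1$. We take $Y=X\times\PP^{d-1}$ and $\beta=\alpha\times\PP^{d-1}$. Consider the operation of intersecting with the pull-backs of $d-1$ general hyperplanes and then pushing forward to $X$. It preserves numerical equivalence and effectivity, and it takes $\beta$ to $\alpha$. The assertion follows from Theorem~\ref{thm_main}~ii), with $t=1$.
\end{proof}

Kleiman's criterion says that a divisor is ample if its degrees on curves are bounded below by a positive multiple of their $H$-degrees. Our last result shows that a sublinear lower bound is enough. By Theorem~\ref{thm_example}, it fails for $\gamma=\theta$.

\begin{corollary}\label{cor_ample}
Let $X$ be a projective variety of dimension $n\geq 2$, let $H$ be an ample Cartier divisor, and let $L$ be an $\RR$-Cartier $\RR$-divisor. If there are $\gamma>\theta$ and $\delta>0$ such that $(L\cdot C)\geq\delta(H\cdot C)^{\gamma}$ for every irreducible curve $C$, then $L$ is ample.
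\end{corollary}

\begin{proof}
We may assume that $\gamma<1$ and, after rescaling $L$ and $\delta$, that $H-L$ is nef. Suppose that $L$ is not ample. Then $L-\epsilon H$ is not nef for any $\epsilon\in(0,1]$. By applying Theorem~\ref{thm_Kleiman} to $D=L-2\epsilon H$, we obtain an irreducible curve $C$ with $\delta(H\cdot C)^{\gamma}<2\epsilon(H\cdot C)$ and $(H\cdot C)\leq c/\epsilon^{n-1}$. Therefore
$$\delta<2c^{1-\gamma}\epsilon^{1-(n-1)(1-\gamma)}.$$
The exponent of $\epsilon$ is positive since $\gamma>\theta$, and we get a contradiction by letting $\epsilon$ go to $0$.
\end{proof}

\end{document}
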